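\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{obs}[lemma]{Observation}

\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\TL}{\operatorname{TL}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Spin model subfactors with graph $A_\infty$]{Spin model subfactors with principal graph $A_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are complex Hadamard matrices whose subfactor has the Temperley--Lieb standard invariant, hence principal graph $A_\infty$. Equivalently, the quantum permutation group of such a matrix is all of $S_n^+$. They exist in every even order $n\geq 6$ and in every order with at least three prime factors, counted with multiplicity. In the second case they are explicit. The proof differentiates the equations for the higher relative commutants along a curve of Hadamard matrices through a Fourier matrix. For suitable curves the first derivative already forces all of these commutants to be minimal.
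\end{abstract}
\maketitle

\section{Introduction}

This paper computes the whole standard invariant of some subfactors built from complex Hadamard matrices. A \emph{complex Hadamard matrix} of order $n$ is a matrix $H\in M_n(\C)$ with entries of modulus one and orthogonal rows. If $\mathcal D$ denotes the diagonal matrices, it determines the \emph{spin model} commuting square
$$\left(\begin{matrix}
\mathcal D & \subset & M_n(\C) \cr
\cup & & \cup \cr
\C & \subset & H\mathcal DH^{-1}
\end{matrix},\ \frac1n\operatorname{Tr}\right)$$
and, by iterating the basic construction, an irreducible hyperfinite subfactor of index $n$ (\cite{JS}).

Each higher relative commutant of this subfactor is the solution space of a finite linear system (\cite{J}). The systems grow exponentially with the level, and the whole sequence is known for very few matrices. Fourier matrices give group subfactors. Twisted tensor products give subfactors with an intermediate subfactor, studied in \cite{N2}, \cite{Bu}, \cite{BB2}. For some other matrices the depth is known to be infinite: see Montgomery \cite{M} for Petrescu's family of order $7$ and for Paley matrices of type II, and Bisch and Nicoara \cite{BiN} for number-theoretic obstructions to finite depth.

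A basic question, going back to Jones' study of these subfactors in \cite{J}, is whether a spin model can have the smallest possible standard invariant, the Temperley--Lieb one with graph $A_\infty$. In the language of \cite{BN}, \cite{BBS}, it asks whether the free quantum permutation group $S_n^+$, $n\geq4$, is the quantum group of some Hadamard matrix. To our knowledge no example was known. The closest result we know of is due to Brannan, Chirvasitu and Freslon \cite{BCF}. They show that for $n\geq 10$ the $n\times n$ magic unitaries with rank one entries, taken together, generate $S_n^+$. Their magic unitaries are not required to come from Hadamard matrices.

We answer the question affirmatively: \emph{if $n\geq 6$ is even, or if $n$ is a product of at least three primes, then some complex Hadamard matrix of order $n$ gives a subfactor with principal graph $A_\infty$} (Corollary \ref{orders}). These orders have density one, and $6$ is the smallest order in which the graph $A_\infty$ can occur.

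The method comes from Nicoara's paper \cite{N1}, where an isolation theorem is proved by differentiating the commuting square relations along a convergent sequence of commuting squares. We differentiate the relations that define the relative commutants, along a sequence converging to a Fourier matrix. The resulting first order conditions have the same simple form at every level. This leads to a criterion which involves only the tangent vector of the family (Theorem \ref{main}).

We then construct curves that satisfy the criterion. For orders with three factors we use the deformation by commuting projections from \cite[Theorem 4.1]{N1}, at three places at once. For orders $2p$ we use the implicit function theorem.

Primes and products of two odd primes are not covered. In particular the expectation, recorded in \cite{N1}, that Petrescu's matrices of prime order give the graph $A_\infty$ is not settled here.

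\section{Preliminaries and a derivative formula}

Let $X$ be a set with $n$ elements and let $V=\C^X$, with basis $(e_x)_{x\in X}$. Elements of $V^{\otimes k}$ are viewed as functions on $X^k$. A function on $X$ acts on $V$ by multiplication, and a permutation $\sigma$ acts by $\sigma e_x=e_{\sigma(x)}$. We say that $\sigma$ \emph{fixes} $\xi\in V^{\otimes k}$ if $\sigma^{\otimes k}\xi=\xi$. We write $1_C$ for the indicator function of a set $C$. The symbol $[\,\cdot\,]$ equals $1$ if the enclosed statement holds and $0$ otherwise.

\begin{defn}
A \emph{magic unitary} is a matrix $u=(u_{xy})_{x,y\in X}$ of projections in a $C^*$-algebra whose rows and columns sum to $1$. We denote by $\Fix_k(u)$ the space of all $\xi\in V^{\otimes k}$ such that
\begin{equation}\label{fix}
\sum_{y\in X^k}\xi(y)\,u_{x_1y_1}\cdots u_{x_ky_k}=\xi(x)1\qquad\text{for all }x\in X^k.
\end{equation}
If $H$ is a complex Hadamard matrix with rows $H_x$, $x\in X$, let $P_{xy}\in M_n(\C)$ be the projection onto the entrywise quotient $H_x/H_y$. Then $P$ is a magic unitary, and we put $\Fix_k(H)=\Fix_k(P)$.
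\end{defn}

For a partition $\pi$ of $\{1,\dots,k\}$, let $\delta_\pi\in V^{\otimes k}$ be the indicator function of the tuples that are constant on the blocks of $\pi$. Let $\TL_k(X)$ be the span of the $\delta_\pi$ with $\pi$ noncrossing. We use three known results.

\begin{theorem}\label{known}\
\begin{enumerate}
\item[(a)] \textup{(\cite{Ba1}, \cite{BC})} $\TL_k(X)\subset\Fix_k(u)$ for every magic unitary $u$, with equality for the universal one, which defines $S_n^+$. If $n\geq4$, the $\delta_\pi$ with $\pi$ noncrossing are linearly independent.
\item[(b)] \textup{(\cite{J}, \cite{Ba2}; see also \cite{BN})} The spin model of $H$ gives a hyperfinite subfactor $M_{-1}\subset M_0$ of index $n$ whose Jones tower satisfies $\dim(M_{-1}'\cap M_{k-1})=\dim\Fix_k(H)$ for all $k$.
\item[(c)] \textup{(\cite{Ba3}, based on \cite{IMPPS})} There is no compact quantum group strictly between $S_5$ and $S_5^+$.
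\end{enumerate}
\end{theorem}

A commuting square gives two subfactors, one for each direction of iteration, and transposing $H$ interchanges them. By \emph{the subfactor of $H$} we mean the one in (b).

\begin{defn}
A complex Hadamard matrix $H$ is of \emph{Temperley--Lieb type} if $\Fix_k(H)=\TL_k(X)$ for all $k$.
\end{defn}

For $n\geq4$ this says that the dimensions in (b) are the Catalan numbers. Equivalently, the relative commutants are generated by the Jones projections and the principal graph is $A_\infty$.

\begin{obs}\label{five}
A magic unitary $u$ generates a quantum subgroup of $S_n^+$, its Hopf image, whose spaces of invariant tensors are the $\Fix_k(u)$ (\cite{BB1}). Let $n=5$ and suppose that the entries of $u$ do not all commute. The direct sum of $u$ and all the permutation matrices then generates a quantum group strictly containing $S_5$. By (c) and (a), every $\xi\in\Fix_k(u)$ fixed by all permutations of $X$ lies in $\TL_k(X)$.
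\end{obs}

For a permutation $\sigma$, an operator $A$ on $V$ and a $\sigma$-invariant function $\varphi$ on $X$, define operators on $V^{\otimes k}$ by
$$\Delta(\sigma,A)=\sum_{m=1}^k\sigma^{\otimes(m-1)}\otimes A\otimes 1^{\otimes(k-m)},\qquad D(\sigma,\varphi)=\Delta(\sigma,\varphi(1-\sigma)).$$
For $\varphi=1$ the sum telescopes:
\begin{equation}\label{tel}D(\sigma,1)=1-\sigma^{\otimes k}.\end{equation}
For every permutation $\tau$ we also have
\begin{equation}\label{conj}
\tau^{\otimes k}D(\sigma,\varphi)(\tau^{-1})^{\otimes k}=D(\tau\sigma\tau^{-1},\varphi\circ\tau^{-1}).
\end{equation}

Now let $X=\Gamma$ be an abelian group of order $n$, and let $T_c$ be the permutation $x\mapsto x+c$. The Fourier matrix of $\Gamma$ is $F(x,\chi)=\chi(x)$, for $x\in\Gamma$, $\chi\in\hat\Gamma$. By a \emph{curve through $F$} we mean a real analytic family of complex Hadamard matrices $H(t)$, $t\in(-\varepsilon,\varepsilon)$, with $H(0)=F$. Its derivative has the form
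\begin{equation}\label{tangent}
H'(0)(x,\chi)=i\chi(x)R(x,\chi),\qquad R(x,\chi)=\sum_{c\in\Gamma}\rho_c(x)\chi(c),
\end{equation}
for unique functions $\rho_c$ on $\Gamma$. Since $R$ is real, $\rho_{-c}=\overline{\rho_c}$.

\begin{lemma}\label{deriv}
Let $H(t)$ be a curve through $F$. Then $\rho_c$ is $T_c$-invariant for every $c$. Let $W_k$ be the space of all $\xi\in V^{\otimes k}$ such that
$$T_c^{\otimes k}\xi=\xi,\qquad D(T_c,\rho_c)\xi=0\qquad\text{for all }c\in\Gamma.$$
Then $\dim\Fix_k(H(t))\leq\dim W_k$ for all $t$ outside a discrete set.
\end{lemma}

\begin{proof}
The vectors $v_g=n^{-1/2}(\chi(g))_{\chi}$, $g\in\Gamma$, form an orthonormal basis. The projection $P_{xy}(t)$ has its range spanned by the unit vector
$$n^{-1/2}H_x(t)/H_y(t)=v_{x-y}+it\sum_c(\rho_c(x)-\rho_c(y))\,v_{x-y+c}+O(t^2).$$
For $x\neq y$ this vector is orthogonal to $v_0$. Taking $y=x+c$ gives $\rho_c(x)=\rho_c(x+c)$, the first assertion.

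We take matrix entries with respect to the basis $(v_g)$. The matrix $P_{xy}(0)$ is diagonal, with $(g,g)$ entry $[y=x-g]$. For $c\neq0$, the expansion above and $\overline{\rho_{-c}}=\rho_c$ show that the $(g+c,g)$ entry of $P_{xy}'(0)$ is
$$i(\rho_c(x)-\rho_c(y))\big([y=x-g]-[y=x-g-c]\big).$$
Put $\varphi_{c,g}(x)=\rho_c(x)-\rho_c(x-g)$. By the invariance of $\rho_c$, this entry equals
\begin{equation}\label{entry}
i\varphi_{c,g}(x)\big([y=x-g]-[y=x-g-c]\big).
\end{equation}

Let $L(t)$ be the linear map sending $\xi$ to the family of matrices
$$\sum_{y\in \Gamma^k}\xi(y)P_{x_1y_1}(t)\cdots P_{x_ky_k}(t)-\xi(x)1,\qquad x\in\Gamma^k.$$
Its kernel is $\Fix_k(H(t))$. Let $d$ be the minimum over $t$ of the dimension of this kernel. Since $L$ is analytic, the minimum is attained outside a discrete set. We must show that $d\leq\dim W_k$.

Choose nonzero $t_j\to0$ and an orthonormal $d$-tuple in each $\ker L(t_j)$. Passing to a subsequence, the tuples converge to an orthonormal $d$-tuple. So it is enough to prove that $\xi\in W_k$ whenever $\xi=\lim\xi_j$ with $L(t_j)\xi_j=0$.

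First, $L(0)\xi=0$. The $(g,g)$ entries of this equation say that $T_g^{\otimes k}\xi=\xi$. Next,
$$\frac{L(t_j)-L(0)}{t_j}\,\xi_j=-\frac1{t_j}L(0)\xi_j ,$$
and the right side consists of diagonal matrices. Letting $j\to\infty$, we see that the off-diagonal entries of $L'(0)\xi$ vanish.

We compute the $(g+c,g)$ entry by the product rule. In the term where the $m$-th factor is differentiated, that factor contributes (\ref{entry}). The factors to its left force $y_l=x_l-g-c$, and those to its right force $y_l=x_l-g$. Since $(T_gf)(x)=f(x-g)$, the entry is the value at $x$ of $iD(T_c,\varphi_{c,g})T_g^{\otimes k}\xi$. Hence $D(T_c,\varphi_{c,g})\xi=0$ for all $g$.

The average of $\varphi_{c,g}$ over $g$ is $\rho_c$ minus a constant, so (\ref{tel}) gives $D(T_c,\rho_c)\xi=0$ for $c\neq0$. For $c=0$ this operator is zero.
\end{proof}

\section{Active subgroups and the main result}

We give a condition on the tangent vector (\ref{tangent}) which forces $W_k\subset\TL_k(\Gamma)$ for all $k$.

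\begin{defn}
A subgroup $K\subset\Gamma$ is \emph{active} for a curve through $F$ if, for every nonzero $c\in K$, the indicator function of each coset of $K$ is a linear combination of the constant function and translates of $\rho_c$.
\end{defn}

Three lemmas are needed. They concern an arbitrary finite set $X$ and a tensor $\xi\in V^{\otimes k}$. The first produces permutations that fix $\xi$. If $C$ is a $\sigma$-invariant set, let $\sigma_C$ be the permutation that agrees with $\sigma$ on $C$ and with the identity elsewhere.

\begin{lemma}\label{partial}
Let $K$ be an abelian group of permutations of $X$ and let $C\subset X$ be $K$-invariant. If $D(\sigma,1_C)\xi=0$ for all $\sigma\in K$, then $\sigma_C$ fixes $\xi$ for all $\sigma\in K$.
\end{lemma}

\begin{proof}
Choose a basis of $V$ consisting of joint eigenvectors of $K$, each supported in $C$ or in its complement. Let $f_1\otimes\dots\otimes f_k$ be a basis tensor with nonzero coefficient in $\xi$. Let $\psi_m\in\hat K$ be the eigencharacter of $f_m$, put $w_0=1$ and $w_m=\psi_1\cdots\psi_m$, and let $I$ be the set of $m$ for which $f_m$ is supported in $C$.

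The operators $D(\sigma,1_C)$ are diagonal in the tensor basis, so their eigenvalues on our tensor vanish:
$$\sum_{m\in I}\big(w_{m-1}(\sigma)-w_m(\sigma)\big)=0\qquad\text{for all }\sigma\in K.$$
Distinct characters are linearly independent, so the lists $(w_{m-1})_{m\in I}$ and $(w_m)_{m\in I}$ agree up to order. Comparing their products gives $\prod_{m\in I}\psi_m=1$. This says that every $\sigma_C$ fixes $f_1\otimes\dots\otimes f_k$.
\end{proof}

The second lemma is the main step. It turns relations that may involve all of $X$ into one that involves only four points. The cancellation in its proof is modelled on the braided commutators of skew-primitive elements in a pointed Hopf algebra.

\begin{lemma}\label{local}
Let $\sigma$ be a permutation, $C$ a $\sigma$-invariant set, and $x\in C$, $y\notin C$ two points moved by $\sigma$. Put $\tau=(x\ y)$, $\sigma'=\tau\sigma^{-1}\tau$ and $C'=\tau(C)$. Assume that $\sigma,\sigma'$ fix $\xi$ and that
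$$D(\sigma,1_C)\xi=D(\sigma',1_{C'})\xi=0.$$
Then $D(\gamma,1_{\{x,y\}})\xi=0$, where $\gamma=\sigma\sigma'=(x\ y)(\sigma x\ \sigma y)$.
\end{lemma}

\begin{proof}
The points $x,y,\sigma x,\sigma y$ are distinct, so $\gamma^2=1$. Put
$$Q=1_C,\quad Q'=1_{C'},\quad A=Q(1-\sigma),\quad A'=Q'(1-\sigma'),$$
and let $\sigma'',Q'',A''$ be the images of $\sigma',Q',A'$ under $Z\mapsto\sigma Z\sigma^{-1}$. Since $Q'$ commutes with $\sigma'$, they are also the images under $Z\mapsto\gamma Z\gamma^{-1}$. Note that $\sigma''\sigma=\gamma$. By the hypotheses and (\ref{conj}), $\xi$ is annihilated by
$$E=\Delta(\sigma,A)\Delta(\sigma',A')-\Delta(\sigma'',A'')\Delta(\sigma,A).$$

For operators $Y,\theta,Z$ on $V$, set
$$B(Y,\theta,Z)=\sum_{1\leq l<m\leq k}\gamma^{\otimes(l-1)}\otimes Y\otimes\theta^{\otimes(m-l-1)}\otimes Z\otimes1^{\otimes(k-m)}.$$
Multiplying out, we find
$$\begin{aligned}
\Delta(\sigma,A)\Delta(\sigma',A')&=\Delta(\gamma,AA')+B(A\sigma',\sigma',A')+B(\sigma A',\sigma,A),\\
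\Delta(\sigma'',A'')\Delta(\sigma,A)&=\Delta(\gamma,A''A)+B(\sigma''A,\sigma'',A'')+B(A''\sigma,\sigma,A).
\end{aligned}$$
The last terms are equal, because $A''\sigma=\sigma A'$. The middle terms are conjugate under $\gamma^{\otimes k}$, because $A$ commutes with $\sigma$ and so $\gamma A\sigma'\gamma^{-1}=\gamma A\sigma^{-1}=\sigma''A$.

Write $Z^\natural=Z+\gamma Z\gamma^{-1}$ for an operator on $V$, and use the same notation on $V^{\otimes k}$ with $\gamma^{\otimes k}$ in place of $\gamma$. Conjugating $Z$ by $\gamma$ does not change $Z^\natural$. Therefore
$$E^\natural=\Delta\big(\gamma,(AA'-A''A)^\natural\big).$$
Using $\sigma''Q=\gamma Q\gamma^{-1}\sigma''$, we compute
$$\begin{aligned}
AA'&=QQ'(1-\sigma')-QQ''(\sigma-\gamma),\\
A''A&=QQ''(1-\sigma)-\gamma\,QQ'(\sigma'-\gamma)\,\gamma^{-1}.
\end{aligned}$$
Hence $(AA'-A''A)^\natural=\big((QQ'-QQ'')(1-\gamma)\big)^\natural$. Now $QQ'$ is the indicator function of $C\setminus\{x\}$, and $QQ''$ is that of $C\setminus\{\sigma x\}$. It follows that
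$$E^\natural=D(\gamma,1_{\{\sigma x,\sigma y\}})-D(\gamma,1_{\{x,y\}}).$$
As $\gamma$ fixes $\xi$, we have $E^\natural\xi=0$. The sum of the two operators $D$ on the right is $D(\gamma,1)$, which annihilates $\xi$ by (\ref{tel}). So each of them annihilates $\xi$.
\end{proof}

The induction step in the third lemma is the argument of \cite{BCF} for the generation of $S_n^+$ by $S_n$ and $S_{n-1}^+$.

\begin{lemma}\label{noncross}
Let $n\geq5$ and let $\gamma=(x\ y)(x'\ y')$, with four distinct points. If $\xi$ is fixed by all permutations of $X$ and $D(\gamma,1_{\{x,y\}})\xi=0$, then $\xi\in\TL_k(X)$.
\end{lemma}

\begin{proof}
We use induction on $n$, for all $k$ at once. Let $n=5$ and let $z$ be the fifth point. Take two noncommuting projections $p,q$ and the magic unitary
$$u=\begin{pmatrix}p&1-p\cr 1-p&p\end{pmatrix}\oplus\begin{pmatrix}q&1-q\cr 1-q&q\end{pmatrix}\oplus 1,$$
indexed by $x,y,x',y',z$. In the basis
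$$f=e_x-e_y,\quad f'=e_{x'}-e_{y'},\quad e_x+e_y,\quad e_{x'}+e_{y'},\quad e_z$$
it is diagonal, with entries $a,b,1,1,1$, where $a=2p-1$ and $b=2q-1$ are involutions.

Consider a basis tensor with nonzero coefficient in $\xi$. Form a word by writing $a$ for each factor $f$, writing $b$ for each factor $f'$, and omitting the other factors. The word has even length, since $\gamma$ fixes $\xi$. The operator $D(\gamma,1_{\{x,y\}})$ is diagonal in the tensor basis. Its eigenvalue on our tensor is $2\nu$, where $\nu$ is the number of letters $a$ in odd positions of the word minus the number in even positions. Thus $\nu=0$. Grouping the letters into consecutive pairs shows that the product of the word is $(ab)^\nu=1$. Hence $\xi\in\Fix_k(u)$, and Observation \ref{five} gives $\xi\in\TL_k(X)$.

Let $n\geq6$ and choose $z$ different from the four points. For $I\subset\{1,\dots,k\}$, define the \emph{slice} $\xi_I$ as the function on $(X\setminus\{z\})^I$ obtained from $\xi$ by setting the variables outside $I$ equal to $z$. Since $\gamma$ fixes $z$, each slice satisfies the hypotheses on $X\setminus\{z\}$. So each slice lies in $\TL_{|I|}(X\setminus\{z\})$.

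In particular there is $\zeta\in\TL_k(X)$ such that $\eta=\xi-\zeta$ vanishes on $(X\setminus\{z\})^k$. As $\eta$ is fixed by all permutations, it vanishes on every tuple that omits some point of $X$. A slice of $\delta_\pi$ is either $0$ or $\delta_{\pi|_I}$, so each $\eta_I$ again lies in $\TL_{|I|}(X\setminus\{z\})$. For any $w\neq z$, the slice $\eta_I$ vanishes on $(X\setminus\{z,w\})^I$. Since $n-2\geq4$, the linear independence in Theorem \ref{known}(a) gives $\eta_I=0$. This holds for every $I$, so $\xi=\zeta$.
\end{proof}

\begin{theorem}\label{main}
Let $\Gamma=K_1\times\dots\times K_r$ be a product of $r\geq2$ nontrivial cyclic groups, of order $n\geq5$. Let $H(t)$ be a curve through the Fourier matrix of $\Gamma$ for which all the $K_j$ are active. Then $H(t)$ is of Temperley--Lieb type for all but countably many $t$.
\end{theorem}

\begin{proof}
By Lemma \ref{deriv} and Theorem \ref{known}(a), it is enough to show that $W_k\subset\TL_k(\Gamma)$ for every $k$. Let $\xi\in W_k$ and let $G$ be the group of permutations fixing $\xi$. It contains the translations. By (\ref{conj}) and (\ref{tel}), $D(T_c,\varphi)\xi=0$ whenever $\varphi$ is a translate of $\rho_c$ or a constant. Since $K_j$ is active,
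\begin{equation}\label{cosets}
D(T_c,1_C)\xi=0\qquad\text{for all }c\in K_j\text{ and all cosets }C\text{ of }K_j.
\end{equation}
By Lemma \ref{partial}, $G$ contains all the corresponding permutations $(T_c)_C$.

Let $c_j$ generate $K_j$. For $x\in\Gamma$ and $j\neq l$, the cycles $(T_{c_j})_{x+K_j}$ and $(T_{c_l})_{x+K_l}$ have only the point $x$ in common. Their commutator is therefore a $3$-cycle on $\{x,x+c_j,x+c_l\}$. These triples form a connected hypergraph on $\Gamma$, so the $3$-cycles generate the alternating group. Thus $G$ contains all even permutations.

Put $\sigma=T_{c_1}$, $C=K_1$, $x=0$, $y=c_2$ and $\tau=(x\ y)$. We claim that $\tau\kappa\in G$ for some permutation $\kappa$ that commutes with $\sigma$ and preserves $C$. If $n$ is even, one of the cycles $(T_{c_j})_{K_j}$ is odd, so $G$ is the full symmetric group and $\kappa=1$ works. If $n$ is odd, there are two distinct cosets $g+K_1$ and $g'+K_1$ other than $C$. Let $\kappa$ exchange $g+c$ and $g'+c$ for all $c\in K_1$. Then $\kappa$ is odd and $\tau\kappa$ is even, which proves the claim.

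Conjugation by $\tau\kappa$ takes $\sigma^{-1}$ to $\sigma'=\tau\sigma^{-1}\tau$ and takes $1_C$ to $1_{\tau(C)}$. By (\ref{cosets}) and (\ref{conj}), the hypotheses of Lemma \ref{local} hold. Hence $D(\gamma,1_{\{x,y\}})\xi=0$ for $\gamma=(x\ y)(\sigma x\ \sigma y)$.

Lemma \ref{partial}, applied to the group $\{1,\gamma\}$, now shows that $(x\ y)\in G$. So $G$ is the full symmetric group, and Lemma \ref{noncross} gives $\xi\in\TL_k(\Gamma)$.
\end{proof}

\section{Existence of curves with enough active subgroups}

Not every solution of the linearized Hadamard equations at a Fourier matrix is tangent to a curve (see \cite{HN}), so the curves required by Theorem \ref{main} have to be constructed. In \cite[Theorem 4.1]{N1} a commuting square is deformed by the product of two commuting elements from its two middle algebras. The first construction adds up three such products, chosen to be mutually orthogonal projections.

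\begin{theorem}\label{three}
Let $\Gamma=\Z_{n_1}\times\Z_{n_2}\times\Z_{n_3}$ with all $n_j\geq2$, and let $K_1,K_2,K_3$ be the three factors. Consider the cosets
$$S_1=(0,0,1)+K_1,\qquad S_2=(1,0,0)+K_2,\qquad S_3=(0,1,0)+K_3.$$
For $|\lambda|=1$ define
$$H_\lambda(x,\chi)=\begin{cases}\lambda\chi(x)&\text{if }x\in S_j\text{ and }\chi|_{K_j}=1\text{ for some }j,\\ \chi(x)&\text{otherwise.}\end{cases}$$
Then $H_\lambda$ is a complex Hadamard matrix. It is of Temperley--Lieb type whenever $\lambda$ is transcendental.
\end{theorem}

\begin{proof}
The cosets are pairwise disjoint: $S_1,S_2$ differ in the third coordinate, $S_2,S_3$ in the first, and $S_1,S_3$ in the second. Hence the rank one projections $Q_j$ onto the vectors $1_{S_j}\in V$ are mutually orthogonal, and
$$U_\lambda=1+(\lambda-1)(Q_1+Q_2+Q_3)$$
is unitary. For a character $\chi$, viewed as a column of $F$, we have $Q_j\chi=[\chi|_{K_j}=1]\,1_{S_j}\chi$. Thus $H_\lambda=U_\lambda F$ has orthogonal rows. Its entries have modulus one by definition.

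For the curve $\lambda=e^{it}$, the function $R$ of (\ref{tangent}) is
$$R(x,\chi)=\sum_j1_{S_j}(x)[\chi|_{K_j}=1]=\sum_j\frac{1_{S_j}(x)}{n_j}\sum_{c\in K_j}\chi(c).$$
So $\rho_c=1_{S_j}/n_j$ for every nonzero $c\in K_j$, and each $K_j$ is active. By Theorem \ref{main}, some $H_\lambda$ is of Temperley--Lieb type.

Since $\bar\lambda=\lambda^{-1}$, the coefficients of the linear system (\ref{fix}) for $H_\lambda$ are Laurent polynomials in $\lambda$ with algebraic coefficients. The system therefore has its largest rank at every transcendental $\lambda$. For such $\lambda$ its solution space has dimension at most $\dim\TL_k(\Gamma)$, and so equals $\TL_k(\Gamma)$.
\end{proof}

With only two factors, cosets in different directions always meet and this construction is not available. When one factor is $\Z_2$, a symmetry removes the obstructions.

\begin{theorem}\label{twop}
Let $p$ be an odd prime and $\Gamma=\Z_2\times\Z_p$. There is a curve through the Fourier matrix of $\Gamma$ for which both factors are active.
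\end{theorem}

\begin{proof}
Index the columns by $\Gamma$ as well, so that $F(g,h)=(-1)^{a\alpha}\omega^{b\beta}$ for $g=(a,b)$, $h=(\alpha,\beta)$ and $\omega=\exp(2\pi i/p)$. Let $e=(1,0)$ and $n=2p$. For a real function $R$ on $\Gamma\times\Gamma$ put
$$H_R(g,h)=F(g,h)\exp(iR(g,h)),\qquad\Phi(R)=\frac1nH_RH_R^*-1.$$
Then $\Phi(R)$ is hermitian with zero diagonal, and we want to solve $\Phi(R)=0$.

\emph{The derivative.} Let $\Lambda$ be the derivative of $\Phi$ at $0$, extended complex linearly. If $R(g,h)=\sum_c\rho_c(g)F(c,h)$, then
\begin{equation}\label{lin}(\Lambda R)(g,g+c)=i\big(\rho_c(g)-\rho_c(g+c)\big).\end{equation}
So a matrix $M$ is of the form $\Lambda R$ exactly when all the sums
\begin{equation}\label{sums}\sum_{g\in C}M(g,g+c),\qquad c\in\Gamma,\ C\text{ a coset of }\langle c\rangle,\end{equation}
vanish. If $M$ is also hermitian, we can take $R$ real, since $\Lambda\bar R=(\Lambda R)^*$.

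\emph{The symmetries.} Define two commuting real linear involutions, on real functions and on matrices, by
$$\begin{aligned}
(s_1R)(g,h)&=R(-g,-h),& (s_1M)(g,g')&=M(-g,-g'),\\
(s_2R)(g,h)&=-R(e-g,e+h),& (s_2M)(g,g')&=(-1)^{a+a'}\overline{M(e-g,e-g')},
\end{aligned}$$
where $g'=(a',b')$. We have $H_{s_1R}(g,h)=H_R(-g,-h)$ and
$$H_{s_2R}(g,h)=(-1)^{a+\alpha+1}\overline{H_R(e-g,e+h)},$$
so $\Phi(s_jR)=s_j\Phi(R)$. Let $\mathcal R$ be the space of real functions fixed by $s_1,s_2$, and $\mathcal M$ the space of hermitian matrices with zero diagonal fixed by $s_1,s_2$. Let $\mathcal C\subset\mathcal M$ consist of the matrices whose entries depend only on $g-g'$. We claim that
\begin{equation}\label{onto}\mathcal M=\Lambda(\mathcal R)+\mathcal C.\end{equation}

Let $M\in\mathcal M$. The two symmetries and $M=M^*$ give
$$M(g+e,g'+e)=(-1)^{a+a'}M(g',g).$$
We check that for each $c$ the sum (\ref{sums}) does not depend on the coset $C$. This is clear if $c=0$ or if $c$ generates $\Gamma$. For $c=e$, taking $g'=g+e$ shows that $M(g+e,g)=0$ for all $g$. For $c$ of order $p$ there are two cosets, and
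$$\sum_{g\in\Z_p}M(g+e,g+c+e)=\sum_{g\in\Z_p}M(g+c,g)=\sum_{g\in\Z_p}M(-g-c,-g),$$
which is the sum (\ref{sums}) for $C=\Z_p$.

Let $M_0(g,g')=\frac1n\sum_{d\in\Gamma}M(g+d,g'+d)$. Then $M_0\in\mathcal C$, and all the sums (\ref{sums}) of $M-M_0$ vanish. So $M-M_0=\Lambda R$ with $R$ real. Averaging over the group generated by $s_1,s_2$, we may take $R\in\mathcal R$. This proves (\ref{onto}).

\emph{The solutions.} By (\ref{onto}) and the implicit function theorem, the set $\mathcal Z=\{R\in\mathcal R:\Phi(R)\in\mathcal C\}$ is a real analytic manifold near $0$. Its tangent space at $0$ contains $\mathcal R\cap\ker\Lambda$.

We show that $\Phi$ vanishes on $\mathcal Z$ near $0$. For $R\in\mathcal Z$ we have $\Phi(R)=F\Theta F^{-1}$ with $\Theta$ diagonal. The matrix
$$H_R^{-1}\Phi(R)H_R=\frac1nH_R^*H_R-1$$
has zero diagonal, since the entries of $H_R$ have modulus one. The linear map that sends a diagonal matrix $\Theta$ to the diagonal part of $H_R^{-1}F\Theta F^{-1}H_R$ is the identity for $R=0$, hence injective for small $R$. Thus $\Theta=0$.

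\emph{The tangent vector.} The function
$$R_0(g,h)=(-1)^\alpha[b=0]+(-1)^a[\beta=0]$$
lies in $\mathcal R$. Its coefficients are $\rho_e(g)=[b=0]$ and $\rho_c(g)=(-1)^a/p$ for $c\in\Z_p$, the others being zero. By (\ref{lin}), $\Lambda R_0=0$. Choose an analytic curve $R(t)$ in $\mathcal Z$ with $R(0)=0$ and $R'(0)=R_0$. Then $H_{R(t)}$ is a curve through $F$, and the formulas for the $\rho_c$ show that $\Z_2$ and $\Z_p$ are active.
\end{proof}

\begin{corollary}\label{orders}
Suppose that $n\geq6$ is even, or that $n$ has at least three prime factors counted with multiplicity. Then there is a complex Hadamard matrix of order $n$ whose subfactor has the Temperley--Lieb standard invariant and principal graph $A_\infty$.
\end{corollary}

\begin{proof}
Either $n=n_1n_2n_3$ with all $n_j\geq2$, or $n=2p$ with $p$ an odd prime. Use Theorem \ref{three} in the first case, and Theorems \ref{twop} and \ref{main} in the second. Then apply Theorem \ref{known}(b).
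\end{proof}

\section{Comments on small orders}

By Haagerup's classification (\cite{H}), a complex Hadamard matrix of order $5$ is equivalent to the Fourier matrix, and one of order $4$ is a twisted tensor product, whose subfactor has an intermediate subfactor. The graph $A_\infty$ requires index at least $4$. So Corollary \ref{orders} starts at the smallest possible order, and it determines exactly the even orders in which $A_\infty$ occurs.

The smallest case of Theorem \ref{three} is $\Gamma=\Z_2^3$. Listing the rows and columns lexicographically, it reads as follows.

\begin{corollary}\label{eight}
For every transcendental $\lambda$ of modulus one, for instance $\lambda=e^{i}$, the subfactor of
$$\begin{pmatrix}
1&1&1&1&1&1&1&1\cr
\lambda&-\lambda&\lambda&-\lambda&1&-1&1&-1\cr
\lambda&1&-\lambda&-1&\lambda&1&-\lambda&-1\cr
\lambda&-1&-\lambda&1&\lambda&-1&-\lambda&1\cr
\lambda&\lambda&1&1&-\lambda&-\lambda&-1&-1\cr
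\lambda&-\lambda&\lambda&-\lambda&-1&1&-1&1\cr
\lambda&\lambda&-1&-1&-\lambda&-\lambda&1&1\cr
1&-1&-1&1&-1&1&1&-1
\end{pmatrix}$$
has index $8$ and principal graph $A_\infty$.
\end{corollary}

\begin{obs}
For fixed $k$, the rank in the proof of Theorem \ref{three} drops for only finitely many $\lambda$. So for all but finitely many roots of unity $\lambda$, the first $k$ relative commutants of $H_\lambda$ are generated by the Jones projections. Hadamard matrices of order $8$ whose entries are roots of unity therefore give subfactors of arbitrarily high supertransitivity.
\end{obs}

\section{Application to quantum permutation groups}

The \emph{quantum permutation group of $H$} is the Hopf image of its magic unitary $P$ (\cite{BN}, \cite{BBS}). A representation of $C(S_n^+)$ is \emph{inner faithful} if its Hopf image is $S_n^+$.

\begin{corollary}
For every $n$ as in Corollary \ref{orders} there is a complex Hadamard matrix whose quantum permutation group is $S_n^+$. In particular $C(S_n^+)$ has an inner faithful representation on $\C^n$ in which every standard generator has rank one.
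\end{corollary}

\begin{proof}
Take $H$ of Temperley--Lieb type. By Observation \ref{five} and Theorem \ref{known}(a), its quantum permutation group has the same invariant tensors as $S_n^+$. By Woronowicz's Tannaka--Krein duality (\cite{W}), the two quantum groups coincide.
\end{proof}

\begin{thebibliography}{IMPPS}

\bibitem[Ba1]{Ba1}T. Banica, \emph{Symmetries of a generic coaction}, Math. Ann. \textbf{314} (1999), 763--780.

\bibitem[Ba2]{Ba2}T. Banica, \emph{Compact Kac algebras and commuting squares}, J. Funct. Anal. \textbf{176} (2000), 80--99.

\bibitem[Ba3]{Ba3}T. Banica, \emph{Homogeneous quantum groups and their easiness level}, Kyoto J. Math. \textbf{61} (2021).

\bibitem[BB1]{BB1}T. Banica and J. Bichon, \emph{Hopf images and inner faithful representations}, Glasg. Math. J. \textbf{52} (2010), 677--703.

\bibitem[BB2]{BB2}T. Banica and J. Bichon, \emph{Random walk questions for linear quantum groups}, Int. Math. Res. Not. (2015), 13406--13436.

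\bibitem[BBS]{BBS}T. Banica, J. Bichon and J.-M. Schlenker, \emph{Representations of quantum permutation algebras}, J. Funct. Anal. \textbf{257} (2009), 2864--2910.

\bibitem[BC]{BC}T. Banica and B. Collins, \emph{Integration over quantum permutation groups}, J. Funct. Anal. \textbf{242} (2007), 641--657.

\bibitem[BN]{BN}T. Banica and R. Nicoara, \emph{Quantum groups and Hadamard matrices}, Panamer. Math. J. \textbf{17} (2007), 1--24.

\bibitem[BiN]{BiN}D. Bisch and R. Nicoara, \emph{Number-theoretic obstructions for commuting square subfactors}, arXiv:2611.40225.

\bibitem[BCF]{BCF}M. Brannan, A. Chirvasitu and A. Freslon, \emph{Topological generation and matrix models for quantum reflection groups}, Adv. Math. \textbf{363} (2020), 106982.

\bibitem[Bu]{Bu}R. Burstein, \emph{Group-type subfactors and Hadamard matrices}, Trans. Amer. Math. Soc. \textbf{367} (2015), 6783--6807.

\bibitem[H]{H}U. Haagerup, \emph{Orthogonal maximal abelian $*$-subalgebras of the $n\times n$ matrices and cyclic $n$-roots}, Operator Algebras and Quantum Field Theory, International Press (1997), 296--322.

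\bibitem[HN]{HN}S. Hopkins and R. Nicoara, \emph{Obstructions to Hadamard deformations of Fourier matrices}, arXiv:2611.21871.

\bibitem[IMPPS]{IMPPS}M. Izumi, S. Morrison, D. Penneys, E. Peters and N. Snyder, \emph{Subfactors of index exactly 5}, Bull. Lond. Math. Soc. \textbf{47} (2015), 257--269.

\bibitem[J]{J}V. F. R. Jones, \emph{Planar algebras, I}, New Zealand J. Math. \textbf{52} (2021), 1--107; arXiv:math/9909027.

\bibitem[JS]{JS}V. F. R. Jones and V. S. Sunder, \emph{Introduction to subfactors}, London Math. Soc. Lecture Note Series \textbf{234}, Cambridge University Press, 1997.

\bibitem[M]{M}M. Montgomery, \emph{The spectrum of spin model angle operators}, arXiv preprint.

\bibitem[N1]{N1}R. Nicoara, \emph{A finiteness result for commuting squares of matrix algebras}, J. Operator Theory \textbf{55} (2006), 295--310.

\bibitem[N2]{N2}R. Nicoara, \emph{Subfactors and Hadamard matrices}, J. Operator Theory \textbf{64} (2010), 453--468.

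\bibitem[W]{W}S. L. Woronowicz, \emph{Tannaka--Krein duality for compact matrix pseudogroups. Twisted $SU(N)$ groups}, Invent. Math. \textbf{93} (1988), 35--76.

\end{thebibliography}

\end{document}
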